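\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\title{On residue rings of bounded arithmetic and pigeonhole fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ID}{\mathrm{I}\Delta_0}
\newcommand{\WPHP}{\mathrm{WPHP}}
\newcommand{\Ka}{K^{\mathrm{alg}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\begin{abstract}
 We prove that the residue field of a model of $\ID + \Omega_1$ at a nonstandard prime is pseudofinite, settling a problem left open by D'Aquino and Macintyre.  We isolate a class of structures, called pigeonhole fields, over which curves have the expected number of points and character sums cancel.  As a consequence, if a first-order sentence holds in all of the rings $\ZZ/N\ZZ$, then $\ID + \Omega_1$ proves that it does.
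\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about weak arithmetic is to find out how much number theory survives without exponentiation.  The standard setting is $\ID + \Omega_1$, which has induction for bounded formulas and asserts that $x^{\log x}$ is total.  No way of counting bounded definable sets exactly is known in this theory.  However, J. Paris, A. Wilkie, and A. Woods show in \cite{pww} that it proves a weak pigeonhole principle, and they deduce that the primes are unbounded.  The same principle gives the four squares theorem \cite{bi}.

The residue fields of models are a natural test of such a theory.  By J. Ax \cite{ax}, a field of characteristic zero satisfies the theory of finite fields exactly when it has one extension of each degree and is pseudo-algebraically closed (PAC).  In \cite{mac}, A. Macintyre verifies both conditions for the residue field of a model of Peano arithmetic at a nonstandard prime.  For open induction, they can fail \cite{mm}.  For $\ID + \Omega_1$, P. D'Aquino and Macintyre prove the first condition in \cite{dm1}, and they go on to study arbitrary quotient fields in \cite{dm2}.  The PAC condition was left open and, to our knowledge, has remained so.  In finite fields it comes from Weil's Riemann hypothesis for curves.  Even the elementary proof of Stepanov and Bombieri uses auxiliary functions whose degree is a power of $p$, and these are too large to be coded without exponentiation.

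Our approach has a parallel in the proof by V. Guingona \cite{g} that dp-small ordered fields are real closed.  There, the absence of a definable combinatorial pattern yields a notion of large set, namely having interior, which is respected by polynomial maps with non-zero Jacobian.  This is then applied to the map that sends an element of a finite extension to its characteristic polynomial (Proposition 3.7 and Lemma 3.9 of \cite{g}, following \cite{mms} and \cite{mmv}).  The point is that each finite extension takes up a large part of the space of polynomials.  We work with a different forbidden pattern, a failure of the weak pigeonhole principle.  Largeness is then given by a measure, and the part taken up by each extension can be computed.  On the line, this determines the Galois group.  On an arbitrary curve, where polynomials become divisors, it gives an Euler product.

We prove two kinds of results.  First, we combine the Euler product with a positivity argument to show that the residue fields of $\ID + \Omega_1$ are pseudofinite, and that the points of a curve modulo $p$ are spread out in the interval $[0,p)$.  Second, we pass from primes to arbitrary moduli, and show that $\ID + \Omega_1$ proves every first-order law of the rings $\ZZ/N\ZZ$.

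\subsection*{Notation}

For a model $M$ of $\ID$, let $\ZZ_M = M \cup -M$ be the associated ring.  For $N \in M$ with $N \ge 2$, we write $M/N$ for $\ZZ_M / N\ZZ_M$ and identify it with the interval $[0,N)$ of $M$.  We freely use the elementary theory of divisibility, including B\'ezout's identity, which is available in $\ID$.  Parameters are allowed in all definitions, and $[n] = \{1, \dots, n\}$.  Polynomials, varieties, and field extensions are meant in the ordinary sense, so their degrees are standard.  Unless it is called affine, a \emph{curve} is smooth, projective, and geometrically irreducible.

\subsection*{Outline}

Section \ref{Sec_Results} recalls the earlier results, defines pigeonhole fields, and states our theorems.  In Section \ref{Sec_PF}, we construct an integral on a pigeonhole field and apply it to characteristic polynomials.  Section \ref{Sec_Curves} treats curves and contains the proofs of Theorem \ref{Thm_Main} and Theorem \ref{Thm_Boxes}.  In Section \ref{Sec_Rings}, we turn to composite moduli, prove Theorem \ref{Thm_Rings}, and end with a question.

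\section{Definitions and Results}\label{Sec_Results}

The only consequence of $\Omega_1$ that we use is the following.

\begin{defn}\label{Defn_WPHP}
 A model $M$ of $\ID$ satisfies $\WPHP$, the \emph{weak pigeonhole principle}, if there is no $\Delta_0$-definable injection $[0,2a) \rightarrow [0,a)$ for any non-zero $a \in M$.
\end{defn}

\begin{thm}[Paris, Wilkie, and Woods \cite{pww}]\label{Thm_PWW}
 Every model of $\ID + \Omega_1$ satisfies $\WPHP$.
\end{thm}

A field $K$ is \emph{PAC} if every geometrically irreducible variety over $K$ has a $K$-point.  For perfect $K$, it is enough that every curve over $K$ have infinitely many $K$-points (see Theorem 11.2.3 of \cite{fj}).  A field is \emph{pseudofinite} if it is perfect, is PAC, and has exactly one extension of each finite degree in its algebraic closure.

\begin{thm}[Ax \cite{ax}]\label{Thm_Ax}
 A field of characteristic zero is pseudofinite if and only if it is elementarily equivalent to a non-principal ultraproduct of the prime fields $\mathbb{F}_\ell$.
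\end{thm}

For comparison, here is what was known about residue fields.  Our proofs do not depend on it.

\begin{thm}[Results of \cite{mac} and \cite{dm1}]\label{Thm_Known}
 Let $p$ be a nonstandard prime of $M$.
 \begin{enumerate}
  \item If $M$ is a model of Peano arithmetic, then $M/p$ is pseudofinite.
  \item If $M \models \ID + \Omega_1$, then $M/p$ has exactly one extension of each finite degree.
 \end{enumerate}
\end{thm}

Very little of $M$ is needed in order to study $M/p$.  We keep only a linear order and one forbidden pattern.

\begin{defn}\label{Defn_PF}
 Let $\mathfrak{K} = (K; +, \cdot, \lhd, \dots)$ be an expansion of a field of characteristic zero in which $\lhd$ is a linear order on $K$ (not required to be compatible with $+$ or $\cdot$).  We call $\mathfrak{K}$ a \emph{pigeonhole field} if, for all $n, d \ge 1$, there is no definable injection
 \[
  [n+1] \times K^d \rightarrow [n] \times K^d.
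 \]
\end{defn}

\begin{prop}\label{Prop_ResPF}
 If $M \models \ID + \WPHP$ and $p \in M$ is a nonstandard prime, then $M/p$, equipped with all $\Delta_0$-definable relations on $[0,p)$, is a pigeonhole field.
\end{prop}

Our main theorem obtains the conclusion of Theorem \ref{Thm_Known} (1) from the hypothesis of Theorem \ref{Thm_Known} (2).

\begin{thm}\label{Thm_Main}
 The underlying field of a pigeonhole field is pseudofinite.  In particular, if $M \models \ID + \Omega_1$ and $p \in M$ is a nonstandard prime, then $M/p$ is pseudofinite.
\end{thm}

The method also locates points with respect to the order of $M$.  For ultraproducts of prime fields, the next statement follows from Weil's bound on exponential sums.  It is the density property used by E. Hrushovski in \cite{h} to axiomatize finite fields with an additive character.

\begin{thm}\label{Thm_Boxes}
 Let $M \models \ID + \WPHP$ and let $p \in M$ be a nonstandard prime.  Let $C \subseteq \mathbb{A}^r$ be a geometrically irreducible affine curve over $M/p$ on which no non-trivial $\ZZ$-linear combination of the coordinates is constant.  Then, for all rationals $0 \le \alpha_i < \beta_i \le 1$, there are infinitely many $(x_1, \dots, x_r) \in C(M/p)$ such that $\alpha_i p < x_i < \beta_i p$ for all $i$.
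\end{thm}

Finally, we describe the other quotients of $M$.  For Peano arithmetic, the rings $M/N$ were analyzed by D'Aquino and Macintyre in response to a question of B. Zilber (see \cite{dm3} and \cite{dm4}).

\begin{thm}\label{Thm_Rings}
 Let $M \models \ID + \WPHP$ and let $\tau$ be a sentence in the language of rings.
 \begin{enumerate}
  \item If $\tau$ holds in $\ZZ/k\ZZ$ for all integers $k \ge 2$, then $\tau$ holds in $M/N$ for all $N \ge 2$ in $M$.
  \item If $\tau$ holds in $\mathbb{F}_\ell$ for all primes $\ell$, then $\tau$ holds in $\ZZ_M / \mathfrak{n}$ for every maximal ideal $\mathfrak{n}$, principal or not.
 \end{enumerate}
\end{thm}

For fixed $\tau$, the assertion that $\tau$ holds modulo $N$ is a $\Delta_0$-formula $\tau^*(N)$.  Thus, Theorem \ref{Thm_PWW}, Theorem \ref{Thm_Rings}, and the completeness theorem give the following.

\begin{cor}\label{Cor_Provable}
 Each of the sentences $(\forall N \ge 2)\, \tau^*(N)$ and $(\forall p \text{ prime})\, \tau^*(p)$ is provable in $\ID + \Omega_1$ if and only if it is true.
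\end{cor}

For instance, for each fixed $d$, $\ID + \Omega_1$ proves Chevalley's theorem that a form of degree $d$ in $d+1$ variables has a non-trivial zero modulo every prime.

\section{Pigeonhole Fields}\label{Sec_PF}

We begin by checking that residue fields satisfy Definition \ref{Defn_PF}.

\begin{proof}[Proof of Proposition \ref{Prop_ResPF}]
 By B\'ezout's identity, $K = M/p$ is a field.  It has characteristic zero because $p$ is nonstandard.  Let $\lhd$ be the order of $M$.  Quantifiers over $[0,p)$ are bounded, so every set definable in the resulting structure is $\Delta_0$-definable in $M$.  Suppose there is a definable injection $[n+1] \times K^d \rightarrow [n] \times K^d$.  Choose a standard $k$ with $(n+1)^k \ge 2n^k$.  Taking the $k$th Cartesian power of the injection and coding tuples as numbers in mixed radix, we get a $\Delta_0$-definable injection $[0, (n+1)^k p^{dk}) \rightarrow [0, n^k p^{dk})$.  This contradicts $\WPHP$ for $a = n^k p^{dk}$.
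\end{proof}

From now until the end of Section \ref{Sec_Curves}, fix a pigeonhole field $\mathfrak{K}$.  Order each $K^r$ lexicographically.  Finite sets of bounded size are then coded by their increasing enumerations.  We identify a finite-dimensional $K$-algebra with a power of $K$ by choosing a basis.

\begin{defn}
 A definable map is \emph{boundedly finite} if there is a finite bound on the size of its fibers.  A definable set is \emph{$d$-small} if it has a boundedly finite map to $K^d$.  A complex-valued function on a definable set is \emph{simple} if it has finite image and definable level sets, and \emph{integrable} if it is a uniform limit of simple functions.  For $\rho : X \rightarrow Y$ boundedly finite and $f : X \rightarrow \mathbb{C}$, let
 \[
  \rho_* f (y) = \sum_{\rho(x) = y} f(x).
 \]
\end{defn}

The operation $\rho_*$ preserves simple functions and integrable functions.  We write $f \otimes g$ for the function $(x,y) \mapsto f(x)g(y)$.  Note that the $K$-points of a proper Zariski closed subset of $\mathbb{A}^d$ form a $(d-1)$-small set.  Indeed, they are zeros of a non-zero polynomial over $K$, which we may take to be monic in the last variable after a linear change of coordinates.

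The next proposition plays the part of Theorem 3.4 and Proposition 3.7 of \cite{g}.  Its proof combines two standard devices: Tarski's passage from the absence of paradoxical decompositions to an invariant measure, and the extreme point argument of Hewitt and Savage \cite{hs}.  Other counting functions are obtained from pigeonhole principles in \cite{ks} and \cite{k}.

\begin{prop}\label{Prop_Integral}
 One can assign a number $\int^d_X f$ to each $d \ge 0$, each $d$-small set $X$, and each integrable $f : X \rightarrow \mathbb{C}$, in such a way that $\int^d_X$ is a positive linear functional and the following hold.
 \begin{enumerate}
  \item $\int^d_{K^d} 1 = 1$.
  \item If $Y$ is $d$-small and $\rho : X \rightarrow Y$ is boundedly finite, then $\int^d_X f = \int^d_Y \rho_* f$.
  \item If $X$ is $d$-small and $Y$ is $e$-small, then $\int^{d+e}_{X \times Y} f \otimes g = \int^d_X f \cdot \int^e_Y g$.
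  \item If $X$ is $(d-1)$-small, then $\int^d_X f = 0$.
 \end{enumerate}
\end{prop}

\begin{proof}
 Let $\mathcal{S}_d$ be the space of real simple functions on $K^d$.  Identify $f \in \mathcal{S}_d$ with $f \otimes 1 \in \mathcal{S}_{d+1}$, and let $\mathcal{S} = \bigcup_d \mathcal{S}_d$, with the supremum norm.  Let $\mathcal{N}_d \subseteq \mathcal{S}_d$ be the span of the functions $\pi_* 1 - \pi'_* 1$, where $\pi, \pi' : X \rightarrow K^d$ are boundedly finite maps with a common domain.  Replacing $X$ with $X \times K$ shows that $\mathcal{N}_d \subseteq \mathcal{N}_{d+1}$.  Let $\mathcal{N} = \bigcup_d \mathcal{N}_d$.

 We claim that no $f \in \mathcal{N}$ satisfies $f \ge 1$.  Suppose one does, and write it as a linear combination of the generators of some $\mathcal{N}_d$ with $d \ge 1$.  The generators are bounded and integer-valued.  So, by approximating the coefficients with rationals and clearing denominators, we may assume that the coefficients are integers.  By exchanging $\pi$ with $\pi'$ where necessary and forming disjoint unions, we get a single pair $\pi, \pi' : X \rightarrow K^d$ with $\pi_* 1 \ge \pi'_* 1 + 1$.  Choose $n \ge 2$ bounding $\pi_* 1$ and let
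 \[
  Y = \{ (i,y) \in [n] \times K^d : i > \pi_* 1 (y) \}.
 \]
 Enumerating the fibers of $\pi$ in increasing order gives a definable bijection between $[n] \times K^d$ and $X \sqcup Y$.  Now map $X \sqcup Y$ to $K^d$, using $\pi'$ on $X$ and the projection on $Y$.  The fiber over $y$ has size $\pi'_* 1(y) + n - \pi_* 1(y) \le n-1$.  Enumerating these fibers gives a definable injection $[n] \times K^d \rightarrow [n-1] \times K^d$.  This contradiction proves the claim.

 By the claim, $\| r + f \| \ge |r|$ for all $r \in \mathbb{R}$ and $f \in \mathcal{N}$.  By the Hahn--Banach theorem, there is a functional $I$ on $\mathcal{S}$ of norm $1$ with $I(1) = 1$ and $I(\mathcal{N}) = 0$, and such a functional is positive.  Hence, the set $\mathcal{C}$ of positive functionals with $I(1) = 1$ and $I(\mathcal{N}) = 0$ is non-empty.  It is convex and weak-$*$ compact, so it has an extreme point $I$.  Extend $I$ to integrable functions by complex linearity and continuity, and set
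 \[
  \int^d_X f = I(\pi_* f)
 \]
 for any boundedly finite $\pi : X \rightarrow K^d$.  This is independent of $\pi$ when $f$ is the indicator of a definable set, because $I(\mathcal{N}) = 0$.  Therefore, it is independent of $\pi$ for all $f$.  This gives (1) and (2).

 For (3), fix a definable $Z \subseteq K^e$ with complement $Z'$, and let $I_Z(f) = I(1_Z \otimes f)$ for $f \in \mathcal{S}$.  This is a positive functional, and replacing $X$ with $Z \times X$ shows that it vanishes on $\mathcal{N}$.  By (2), $I$ is invariant under permutations of the coordinates, so $I_Z + I_{Z'} = I$.  Let $t = I(1_Z)$.  If $0 < t < 1$, then $I_Z / t$ and $I_{Z'} / (1-t)$ lie in $\mathcal{C}$, so $I_Z = tI$ because $I$ is extreme.  If $t$ is $0$ or $1$, the same equation follows from positivity.  Now (3) follows by linearity and continuity.

 For (4), the sets $K^{d-1} \times \{ c \}$ for $c \in K$ are disjoint and have the same integral by (2).  As $K$ is infinite, this integral is zero.
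\end{proof}

Fix such an integral and let $\mu_d(X) = \int^d_X 1$.  We now apply it to the characteristic polynomial map, which is the map $G$ of Lemma 3.9 of \cite{g}.  The conclusion is due to D'Aquino and Macintyre \cite{dm1} for residue fields, and to T. Scanlon \cite{s} for fields with a strong ordered Euler characteristic.

\begin{prop}\label{Prop_Galois}
 For each $m \ge 1$, $K$ has exactly one extension $K_m$ of degree $m$ in $\Ka$.
\end{prop}

\begin{proof}
 Identify the monic polynomials of degree $n$ with $K^n$.  Let $A$ be an \'etale $K$-algebra of dimension $n$, and let $G_A : A \rightarrow K^n$ send an element to its characteristic polynomial.  Let $A'$ be the set of $\alpha \in A$ such that $G_A(\alpha)$ is separable.  This is the complement of a hypersurface, so $\mu_n(A') = 1$.  The image $U_A = G_A(A')$ is the set of monic $u$ with $K[y]/(u) \cong A$, and the fiber over $u$ corresponds to the set of such isomorphisms.  Hence,
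 \[
  \mu_n(U_A) = 1 / |\Aut A| \ge 1 / n!.
 \]
 As $A$ runs over the isomorphism classes, the sets $U_A$ partition the separable polynomials, which have measure $1$.  So there are finitely many classes, and $\sum_A 1 / |\Aut A| = 1$.

 If $A = \prod_i L_i^{k_i}$ with the $L_i$ non-isomorphic fields, then $|\Aut A| = \prod_i |\Aut L_i|^{k_i} k_i!$.  A field $L$ of degree $m$ has $m / |\Aut L|$ copies in $\Ka$.  Therefore, if $s_m$ is the number of extensions of degree $m$ in $\Ka$, then
 \[
  \frac{1}{1-T} = \sum_A \frac{T^{\dim A}}{|\Aut A|} = \exp \left( \sum_{m \ge 1} s_m \frac{T^m}{m} \right)
 \]
 as formal power series.  Taking logarithms, $s_m = 1$ for all $m$.
\end{proof}

A finite group with at most one subgroup of each order is cyclic, so $\Gal(\Ka/K)$ is procyclic.  Fix a topological generator $\sigma$; then $K_m$ is the fixed field of $\sigma^m$.  The squares have index $2$ in $K^\times$.  Let $\chi : K^\times \rightarrow \{ \pm 1 \}$ be the corresponding character, which is a simple function.

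\begin{lem}\label{Lem_Norm}
 For each $m$, some element of $K_m^\times$ has a norm that is not a square in $K$.
\end{lem}

\begin{proof}
 Write $K_{2m} = K_m(\beta)$ with $\beta^2 \in K_m$, and let $\gamma = \prod_{i<m} \sigma^i(\beta)$.  Then $\gamma^2$ is the norm of $\beta^2$, and $\sigma(\gamma)/\gamma = \sigma^m(\beta)/\beta = -1$.
\end{proof}

\section{Curves over Pigeonhole Fields}\label{Sec_Curves}

We first show that certain character sums along curves vanish, and then use them to count points.  Divisors are written as sums of $\Ka$-points, so a divisor is $K$-rational when it is fixed by $\sigma$.

\begin{defn}\label{Defn_Pair}
 Let $X$ be a curve over $K$.  A \emph{character pair} on $X$ is a pair $(h, \theta)$ with $h \in K(X)^\times$ of one of two types.
 \begin{itemize}
  \item \emph{Multiplicative:} $h$ has a zero or pole of odd order, and $\theta = \chi$.
  \item \emph{Additive:} $h$ is non-constant, and $\theta$ is a non-trivial integrable homomorphism from $(K,+)$ to the unit circle.
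 \end{itemize}
\end{defn}

Fix such a pair, and let $U$ be $X$ with the zeros and poles of $h$ removed.  For a $K$-rational divisor $D = \sum n_P P$ supported on $U$, let
\[
 \theta[D] = \chi \left( \prod h(P)^{n_P} \right) \quad \text{or} \quad \theta[D] = \theta \left( \sum n_P h(P) \right),
\]
according to the type.  Thus, $\theta[D + D'] = \theta[D] \theta[D']$.  For $P \in U(K_m)$, let $\theta_m(P) = \theta[P + \sigma P + \dots + \sigma^{m-1} P]$, and let $\theta_m$ be zero at the other points of $X(K_m)$.  The map $h$ shows that $X(K_m)$ is $m$-small, so we may define
\[
 c_m(X,h) = \int^m_{X(K_m)} \theta_m.
\]

Let $\mathcal{D}_n$ be the set of $\sigma$-stable $n$-element subsets of $U(\Ka)$, viewed as divisors.  These subsets lie in $U(K_{n!})$, so $\mathcal{D}_n$ is a definable set.  It is $n$-small, by means of the characteristic polynomial map
\[
 G : \mathcal{D}_n \rightarrow K^n, \qquad G(D) = \prod_{P \in D} (y - h(P)).
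\]
The computation in Proposition \ref{Prop_Galois} now becomes an Euler product.  To state it, let
\[
 \Lambda_n(c_1, \dots, c_n) = \sum_{k_1 + 2k_2 + \dots + nk_n = n} \ \prod_{m=1}^n \frac{c_m^{k_m}}{m^{k_m} k_m!}.
\]

\begin{lem}\label{Lem_Euler}
 We have $\int^n_{\mathcal{D}_n} \theta[D] = \Lambda_n(c_1(X,h), \dots, c_n(X,h))$.
\end{lem}

\begin{proof}
 Fix $(k_m)$ with $\sum m k_m = n$.  From $\prod_m U(K_m)^{k_m}$, remove the tuples in which some entry is defined over a smaller field than that of its factor, and those in which two entries are conjugate.  The removed set is $(n-1)$-small.  Send each remaining tuple to the union $D$ of the $\sigma$-orbits of its entries.  This map is $\left( \prod_m m^{k_m} k_m! \right)$-to-one onto the set of $D \in \mathcal{D}_n$ having $k_m$ orbits of size $m$ for each $m$.  Moreover, $\theta[D]$ is the product of the values $\theta_m$ at the entries.  By Proposition \ref{Prop_Integral}, the integral of $\theta[D]$ over this set is the term of $\Lambda_n$ indexed by $(k_m)$.
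\end{proof}

Let $\mm = \sum_{P \notin U} (1 + |v_P(h)|) P$, so that $\deg \mm \le 4 \deg h$.  Let $A_\mm$ be the ring of functions in $K(X)$ that are regular at the points of $\mm$, modulo those that vanish on $\mm$.

\begin{lem}\label{Lem_Reciprocity}
 For $\varphi \in K(X)^\times$ with divisor supported on $U$, the value $\theta[\dv \varphi]$ depends only on the class of $\varphi$ in $A_\mm^\times$.  The resulting character of $A_\mm^\times$ is non-trivial.
\end{lem}

\begin{proof}
 Weil reciprocity and the residue theorem (see Chapters II and III of \cite{serre}) give
 \begin{align*}
  \prod_{P \in U} h(P)^{v_P(\varphi)} &= \prod_{P \notin U} \varphi(P)^{v_P(h)}, \\
  \sum_{P \in U} v_P(\varphi) h(P) &= - \sum_{P \notin U} \Res_P ( h \, d\varphi / \varphi ).
 \end{align*}
 If $\varphi \equiv 1$ modulo $\mm$, then the right sides are $1$ and $0$ respectively.  This proves the first assertion.

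 For the second, we prescribe $\varphi$ at one closed point $Q$ of $\mm$ and take $\varphi \equiv 1$ on the rest of $\mm$.  In the multiplicative case, take $Q$ with $v_Q(h)$ odd.  By Lemma \ref{Lem_Norm}, we may choose $\varphi(Q) \in K(Q)^\times$ with non-square norm, and then $\theta[\dv \varphi] = -1$.  In the additive case, let $Q$ be a pole of $h$, say of order $r$, and let $t \in K(X)$ be a local parameter at $Q$.  Take $\varphi \equiv 1 + ct^r$ modulo $t^{r+1}$, where $c$ is regular at $Q$.  The sum of the residues is $r$ times the trace of $(c t^r h)(Q)$ from $K(Q)$ to $K$.  As $c$ varies, this takes every value in $K$.
\end{proof}

The next proposition corresponds to the classical fact that the $L$-function of a ramified character is a polynomial.  The usual proof counts divisors one linear system at a time.  Our integral is not known to satisfy Fubini's theorem for such fibrations, so we use an involution instead.

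\begin{prop}\label{Prop_Vanish}
 Let $g$ be the genus of $X$.  If $n$ is divisible by $\deg h$ and $n \ge 2g + 4 \deg h$, then
 \[
  \Lambda_n(c_1(X,h), \dots, c_n(X,h)) = 0.
 \]
\end{prop}

\begin{proof}
 Let $J = \int^n_{\mathcal{D}_n} \theta[D]$.  By Lemma \ref{Lem_Euler}, we must show that $J = 0$.

 Let $H$ be $2n / \deg h$ times the divisor of zeros of $h - 1$.  It is effective, $K$-rational, of degree $2n$, and supported on $U$.  We regard elements $\varphi$ of the Riemann--Roch space $L(H)$ as sections of $\mathcal{O}(H)$, and write $Z(\varphi) = \dv \varphi + H$ for the divisor of zeros.  Since $n - \deg \mm > 2g - 2$, the Riemann--Roch theorem gives the following, over $\Ka$.
 \begin{itemize}
  \item[($*$)] For every effective divisor $D$ on $U$ of degree at most $n$, the restriction map from $L(H)$ to the sections of $\mathcal{O}(H)$ on $\mm + D$ is onto.
 \end{itemize}
 Fix $u \in A_\mm^\times$.  By ($*$), the elements of $L(H)$ with class $u$ form a coset $L_u$ of $V = L(H - \mm)$, which we view as an affine space over $K$.  For every point $\varphi$ of $L_u$, the divisor $Z(\varphi)$ is supported on $U$.  By Lemma \ref{Lem_Reciprocity}, $\theta[Z(\varphi)]$ has a constant value $\kappa_u$ on $L_u(K)$, and $\kappa_u$ takes at least two values as $u$ varies.  So it suffices to prove that $J = \kappa_u \overline{J}$.

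 By ($*$), for each $P \in U(\Ka)$, the condition $Z(\varphi) \ge 2P$ has codimension $2$ in $L_u$.  Hence, the $\varphi$ with a multiple zero lie in a proper closed subset.  As $K$ is infinite, there is $\varphi_0 \in L_u(K)$ with $2n$ distinct zeros.

 Given $\varphi_1, \dots, \varphi_n \in V$, call an $n$-element set $\{ P_1, \dots, P_n \} \subseteq U(\Ka)$ \emph{good} if $\det (\varphi_i(P_j))_{1 \le i,j \le n} \neq 0$.  By ($*$), any one such set is good for a non-empty Zariski open set of tuples $(\varphi_i)$.  So we may fix $K$-rational $\varphi_1, \dots, \varphi_n \in V$ for which every $n$-element subset of $Z(\varphi_0)$ is good.  Let $W \subseteq L_u$ be the $n$-dimensional affine space through $\varphi_0$ with directions $\varphi_1, \dots, \varphi_n$.  For each good $D$, there is a unique $\varphi_D \in W(\Ka)$ vanishing on $D$.  If $D$ is $\sigma$-stable, then $\varphi_D \in W(K)$ by uniqueness.

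 Let $W^\circ$ be the set of $\varphi \in W$ such that $Z(\varphi)$ consists of $2n$ distinct points and all of its $n$-element subsets are good.  It contains $\varphi_0$, and we claim that it is Zariski open.  Indeed, the tuples $(\varphi, P_1, \dots, P_{2n})$ with $Z(\varphi) = \sum P_j$ form a closed subset of $W \times X^{2n}$.  Within this subset, it is a closed condition that two of the $P_j$ coincide or that $\det (\varphi_i(P_j))_{1 \le i,j \le n} = 0$.  As $X$ is projective, the image $W \setminus W^\circ$ of this locus is closed.

 Let $E$ be the definable set of good $D \in \mathcal{D}_n$ with $\varphi_D \in W^\circ$.  We check that $\mathcal{D}_n \setminus E$ is $(n-1)$-small.  The variety $U^n$ is geometrically irreducible and the determinant does not vanish identically on it, so its zero set has dimension less than $n$.  Hence, $G$ maps the sets that are not good into a proper closed subset of $\mathbb{A}^n$.  On the good sets outside $E$, the map $D \mapsto \varphi_D$ has fibers of size at most $\binom{2n}{n}$ and takes values in the proper closed subset $W \setminus W^\circ$ of $W \cong \mathbb{A}^n$.  So both parts are $(n-1)$-small.

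 For $D \in E$, let $D^* = Z(\varphi_D) - D$.  Then $D^* \in E$ and $\varphi_{D^*} = \varphi_D$, so $D \mapsto D^*$ is a definable involution of $E$.  Also, $\theta[D] \theta[D^*] = \kappa_u$.  By Proposition \ref{Prop_Integral},
 \[
  J = \int^n_E \theta[D] = \int^n_E \theta[D^*] = \kappa_u \int^n_E \overline{\theta[D]} = \kappa_u \overline{J}. \qedhere
 \]
\end{proof}

The polynomial $\Lambda_n$ has positive coefficients.  So, if the numbers $c_m$ were non-negative, Proposition \ref{Prop_Vanish} would force $c_1 = 0$.  We arrange this, in the limit, by correlating a character sum with its translates.  The use of translates goes back to van der Corput and Davenport, and the use of positive coefficients is in the spirit of Rankin's method.

\begin{thm}\label{Thm_Cancel}
 If $(h, \theta)$ is a character pair on a curve $Y$ over $K$, then $c_1(Y,h) = 0$.
\end{thm}

\begin{proof}
 Choose a non-constant $x \in K(Y)$, say of degree $s$.  After a fractional linear transformation, we may assume that $x$ is unramified over $\infty$ and that no zero or pole of $h$ lies over $\infty$.  Let $\Sigma \subseteq \Ka$ be the finite set consisting of the branch values of $x$ and its values at the zeros and poles of $h$.  For $a, b \in K$ with $a - b \notin \Sigma - \Sigma$, let
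 \[
  X_{ab} = \{ (P,Q) \in Y \times Y : x(P) + a = x(Q) + b \}.
 \]
 This is the fiber product of two covers of $\mathbb{P}^1$ with disjoint branch loci, so it is smooth.  Over $\Ka$, the Galois closures of the two covers intersect in an unramified extension of the rational function field, which must be trivial.  Hence, they are linearly disjoint, and $X_{ab}$ is geometrically irreducible.

 Define $h_{ab}(P,Q)$ to be $h(P)/h(Q)$ in the multiplicative case and $h(P) - h(Q)$ in the additive case.  Suppose that $(P,Q) \in X_{ab}$ and $P$ is a zero or pole of $h$.  Then $x(Q) \notin \Sigma \cup \{ \infty \}$.  So $h$ is a unit at $Q$, and the first projection $X_{ab} \rightarrow Y$ is unramified at $(P,Q)$.  It follows that $h_{ab}$ has a zero or pole of odd order in the multiplicative case, and has a pole in the additive case.  Thus, $(h_{ab}, \theta)$ is a character pair on $X_{ab}$.

 We have $\deg h_{ab} \le 2s \deg h$.  Also, $X_{ab}$ is a cover of $\mathbb{P}^1$ of degree $s^2$ with at most $2|\Sigma|$ branch values, so its genus is bounded independently of $a$ and $b$.  Therefore, we can fix one $n$ to which Proposition \ref{Prop_Vanish} applies for all the pairs $(X_{ab}, h_{ab})$.

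 For $m \le n$, let $\mathcal{H}_m$ be the Hilbert space obtained from the integrable functions on $K_m$ with the positive semidefinite form $\langle f, f' \rangle = \int^m_{K_m} f \overline{f'}$.  For $a \in K$ and $z \in K_m$, let
 \[
  F_{m,a}(z) = \sum_{P \in Y(K_m),\ x(P) + a = z} \theta_m(P).
 \]
 Then $|F_{m,a}| \le s$.  At all but finitely many points of $X_{ab}(K_m)$, we have $\theta_m(P,Q) = \theta_m(P) \overline{\theta_m(Q)}$.  Pushing forward along $(P,Q) \mapsto x(P) + a$ gives
 \[
  c_m(X_{ab}, h_{ab}) = \langle F_{m,a}, F_{m,b} \rangle.
 \]

 Choose $a_1, a_2, \dots \in K$ with $a_i - a_j \notin \Sigma - \Sigma$ for $i \neq j$.  Passing to a subsequence, we may assume that, for each $m \le n$, the bounded sequence $F_{m,a_i}$ converges weakly to some $w_m \in \mathcal{H}_m$.  By Proposition \ref{Prop_Vanish}, for $i \neq j$,
 \[
  \Lambda_n \left( \langle F_{1,a_i}, F_{1,a_j} \rangle, \dots, \langle F_{n,a_i}, F_{n,a_j} \rangle \right) = 0.
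 \]
 Letting first $j$ and then $i$ tend to infinity, we get
 \[
  0 = \Lambda_n \left( \|w_1\|^2, \dots, \|w_n\|^2 \right) \ge \|w_1\|^{2n} / n!.
 \]
 So $w_1 = 0$.  Finally, $c_1(Y,h) = \langle F_{1,a_i}, 1 \rangle$ for every $i$, and hence $c_1(Y,h) = \langle w_1, 1 \rangle = 0$.
\end{proof}

To count points, we express the number of points in a fiber in terms of quadratic characters on auxiliary curves.

\begin{thm}\label{Thm_Points}
 For every curve $C$ over $K$, we have $\mu_1(C(K)) = 1$.
\end{thm}

\begin{proof}
 Let $g$ be the genus of $C$, and choose a $K$-rational divisor of degree $s \ge 2g + 3$.  By the Riemann--Roch theorem, every effective divisor of degree at most $4$ imposes independent conditions on its complete linear system.  So the members that contain a divisor of the form $3P$ or $2P + 2Q$ lie in a closed set of codimension at least $2$.  A general pencil avoids this set and has no base points.  As $K$ is infinite, we get a map $x : C \rightarrow \mathbb{P}^1$ over $K$, of degree $s$, all of whose non-trivial inertia groups are generated by transpositions.  The geometric monodromy group is transitive and is generated by the inertia groups, so it is $S_s$.  Hence, the Galois closure of $K(C)/K(x)$ has group $S_s$ and is regular over $K$.

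 For $z \in K$ not a branch value, $\sigma$ permutes the fiber $x^{-1}(z)$.  This determines a conjugacy class $\Fr(z)$ of $S_s$, which depends definably on $z$.  In the integrals below, we ignore finitely many $z$.  Let $\Delta \in K(x)$ be the discriminant of the minimal polynomial of a primitive element of $K(C)/K(x)$.  Then $\sgn \Fr(z) = \chi(\Delta(z))$ for all but finitely many $z$.  Since transpositions are odd, $\Delta$ has odd order at each branch value.  There is at least one branch value, as $s > 1$.

 For a partition $\lambda$ of $s$, let $S_\lambda \le S_s$ be the Young subgroup, let $\pi_\lambda$ be the permutation character of $S_s$ on $S_s / S_\lambda$, and let $Y_\lambda \rightarrow \mathbb{P}^1$ be the cover corresponding to $S_\lambda$.  Then $Y_\lambda$ is a curve over $K$, and it has $\pi_\lambda(\Fr(z))$ rational points over $z$.  Suppose that $\lambda \neq (1, \dots, 1)$.  Then every transposition fixes a coset of $S_\lambda$, so $Y_\lambda$ has an unramified point over each branch value.  At such a point, $\Delta$ has odd order.  Thus, $(\Delta, \chi)$ is a character pair on $Y_\lambda$, and Theorem \ref{Thm_Cancel} gives
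 \[
  \int^1_K (\sgn \cdot \pi_\lambda)(\Fr(z)) = c_1(Y_\lambda, \Delta) = 0.
 \]

 The character $\pi_\lambda$ is non-zero at a permutation exactly when the cycle type refines $\lambda$.  By triangularity, the functions $\sgn \cdot \pi_\lambda$ form a basis of the class functions on $S_s$.  By Frobenius reciprocity, the average of $\sgn \cdot \pi_\lambda$ over $S_s$ is the average of $\sgn$ over $S_\lambda$, which is zero for $\lambda \neq (1, \dots, 1)$.  Counting dimensions, these functions span the class functions of average zero.  One such class function is $\mathrm{fix} - 1$, where $\mathrm{fix}$ counts fixed points.  Therefore,
 \[
  \mu_1(C(K)) = \int^1_K \mathrm{fix}(\Fr(z)) = 1. \qedhere
 \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
 Finite sets have $\mu_1$-measure zero.  So, by Theorem \ref{Thm_Points}, every curve over $K$ has infinitely many $K$-points, and $K$ is PAC.  As $K$ has characteristic zero, Proposition \ref{Prop_Galois} shows that it is pseudofinite.  The second assertion follows from Theorem \ref{Thm_PWW} and Proposition \ref{Prop_ResPF}.
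\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Boxes}]
 Let $K = M/p$, with the structure from Proposition \ref{Prop_ResPF}.  For $x \in [0,p)$, let $\st(x/p) \in [0,1]$ be the standard part of $x/p$, and let $\theta(x) = \exp(2 \pi i \st(x/p))$.  This is a non-trivial character of $(K,+)$.  For standard $j < k$, it varies by at most $2\pi/k$ on the definable set $\{ x : jp \le kx < (j+1)p \}$, so it is integrable.

 Up to finitely many points, $C(K)$ is the set of $K$-points of the smooth projective model of $C$.  By Theorem \ref{Thm_Points} and the additive case of Theorem \ref{Thm_Cancel}, for $k \in \ZZ^r$,
 \[
  \int^1_{C(K)} \theta(k_1 x_1 + \dots + k_r x_r) =
  \begin{cases}
   1 & \text{ if } k = 0, \\
   0 & \text{ otherwise.}
  \end{cases}
 \]
 Trigonometric polynomials are uniformly dense in the continuous functions $f$ on $(\mathbb{R}/\ZZ)^r$.  So, for all such $f$, the integral of $f(\st(x_1/p), \dots, \st(x_r/p))$ over $C(K)$ is the Haar integral of $f$.  Take $f \ge 0$ non-zero and supported in $\prod_i (\alpha_i, \beta_i)$.  The integral is positive, so the integrand is non-zero at infinitely many points of $C(K)$.  These points are as required.
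\end{proof}

\section{Residue Rings}\label{Sec_Rings}

In this section, fix $M \models \ID + \WPHP$.  We follow the plan used for Peano arithmetic in \cite{dm3} and \cite{dm4}, treating prime powers with valuations and general moduli with the method of Feferman and Vaught \cite{fv}.  With Theorem \ref{Thm_Main} available, what remains is to check that bounded induction suffices.

We use the Ax--Kochen--Ershov theorems in the following form (see \cite{vdd} and \cite{pr}).  The theory of a Henselian valued field of residue characteristic zero is determined by the theories of its residue field and value group.  A Henselian valued field of characteristic zero with residue field $\mathbb{F}_p$, whose value group is a $\ZZ$-group with least positive element $v(p)$, is elementarily equivalent to $\mathbb{Q}_p$.

A \emph{power} of a prime $p \in M$ is a non-zero element of $M$ with no other prime divisor.

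\begin{lem}\label{Lem_PrimePower}
 Let $q > 1$ be a power of a prime $p \in M$, and suppose that $M/q \models \tau$.  Let $T$ be the set of standard primes $\ell$ such that $\ZZ/\ell^k\ZZ \models \tau$ for some $k \ge 1$.  If $p$ is standard, then $p \in T$.  Otherwise, $T$ is infinite.
\end{lem}

\begin{proof}
 The powers of $p$ are linearly ordered by divisibility, and each non-zero element of $M$ is a power of $p$ times an element prime to $p$.  So the localization $O$ of $\ZZ_M$ at $p$ is a valuation ring.  Its residue field is $M/p$, and $v(p)$ is the least positive value.  Given a power $u$ of $p$ and a standard $r \ge 1$, let $w$ be the largest power of $p$ with $w^r \le u$.  Then $u = p^i w^r$ for some $i < r$.  Hence, the value group is a $\ZZ$-group.

 Next, the local ring $O/qO = M/q$ is Henselian.  Indeed, let $f$ be a monic polynomial over it with a simple root $a$ modulo $p$.  By bounded induction, there is a largest divisor $u > 1$ of $q$ such that $f$ has a root $b$ modulo $u$ with $b \equiv a$ modulo $p$.  If $u \neq q$, then $b - f(b) f'(b)^{-1}$ is such a root modulo $pu$.  So $u = q$.

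 Let $O^h$ be the Henselization of $O$.  It is a valuation ring with the same residue field and value group.  Henselization of local rings commutes with quotients, so $O^h / qO^h \cong M/q$.  Thus, $O^h$ satisfies the first-order statement that $\tau$ holds in the quotient by some non-zero non-unit.  If $p$ is standard, then $O^h$ is elementarily equivalent to the ring $\ZZ_p$ of $p$-adic integers.  If $p$ is nonstandard, then, by Proposition \ref{Prop_ResPF}, Theorem \ref{Thm_Main}, and Theorem \ref{Thm_Ax}, it is elementarily equivalent to a non-principal ultraproduct of the rings $\ZZ_\ell$.  In both cases, transferring the statement gives the result.
\end{proof}

Now fix $N \ge 2$ in $M$ and let $R = M/N$.  Let $\Pi$ be the set of primes dividing $N$, and let $q_p$ be the largest power of $p$ dividing $N$.  Let $\mathcal{B}$ be the Boolean algebra of $\Delta_0$-definable subsets of $\Pi$.  It contains the singletons, so it is atomic.

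\begin{lem}\label{Lem_CRT}
 The map $R \rightarrow \prod_{p \in \Pi} M/q_p$ is injective, and its image contains every $\Delta_0$-definable family $(b_p)_{p \in \Pi}$.
\end{lem}

\begin{proof}
 If every $q_p$ divides $a$, then $N / \gcd(a,N)$ has no prime divisor, so $N$ divides $a$.  For the second assertion, apply induction on $z$ to the $\Delta_0$-statement that some $b < N$ satisfies $b \equiv b_p$ modulo $q_p$ for all $p \le z$ in $\Pi$.  At a step $z = p \in \Pi$, B\'ezout's identity lets us change $b$ modulo $q_p$ without changing it modulo $N/q_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Rings} (1)]
 For a ring formula $\eta$ and a tuple $a$ from $R$, let $\| \eta(a) \|$ be the set of $p \in \Pi$ such that $M/q_p \models \eta(a)$.  This set lies in $\mathcal{B}$.  For each ring formula $\xi(y)$, there are ring formulas $\eta_1(y), \dots, \eta_k(y)$, exactly one of which holds of any given tuple, and a formula $\Phi$ of Boolean algebras, such that
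 \[
  R \models \xi(a) \iff \mathcal{B} \models \Phi( \| \eta_1(a) \|, \dots, \| \eta_k(a) \| ).
 \]
 This is proved by induction on $\xi$, as in \cite{fv}.  The atomic case is the injectivity in Lemma \ref{Lem_CRT}, and connectives are immediate.  Suppose that the $\eta_j$ and $\Phi$ work for $\xi(z,y)$.  Then $R \models \exists z\, \xi(z,a)$ if and only if there is a partition $B_1, \dots, B_k$ of $\Pi$ in $\mathcal{B}$ that satisfies $\Phi$ and has $B_j \subseteq \| \exists z\, \eta_j(z,a) \|$ for all $j$.  Indeed, given such a partition, let $b_p$ for $p \in B_j$ be the least witness to $\eta_j(z,a)$ in $M/q_p$, and apply Lemma \ref{Lem_CRT}.  After each step, we pass to Boolean combinations to make the formulas exclusive and exhaustive.  The formulas obtained depend only on $\xi$, so they also work for every standard modulus.

 Apply this to the sentence $\tau$, and let $B_j = \| \eta_j \|$.  By Skolem's quantifier elimination for atomic Boolean algebras, there is $t \ge 1$ such that the truth of $\Phi$ at a partition, in any atomic Boolean algebra, depends only on the number of atoms below each part, counted up to $t$.  Choose a finite $\Pi_0 \subseteq \Pi$ with exactly $\min(t, |B_j|)$ elements in each $B_j$.  By Lemma \ref{Lem_PrimePower}, for each $p \in \Pi_0$, there is a standard prime power $\ell_p^{k_p} > 1$ such that $\ZZ/\ell_p^{k_p}\ZZ$ and $M/q_p$ satisfy the same $\eta_j$.  We can make the primes $\ell_p$ distinct, by taking $\ell_p = p$ when $p$ is standard and choosing a new prime for each of the others.  Let $N_0 = \prod_{p \in \Pi_0} \ell_p^{k_p}$.  Then $R \models \tau$ if and only if $\ZZ/N_0\ZZ \models \tau$, and the latter holds by assumption.
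\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Rings} (2)]
 For standard $p$, we have $M/p = \mathbb{F}_p$.  For nonstandard $p$, the field $M/p$ is pseudofinite of characteristic zero.  So, by Theorem \ref{Thm_Ax}, $\tau$ holds in $M/p$ for every prime $p$ of $M$.

 Choose $N \ge 2$ in $\mathfrak{n}$ and regard $\mathfrak{n}$ as an ideal of $R = M/N$.  For $B \in \mathcal{B}$, let $e_B \in R$ be the idempotent with support $B$, given by Lemma \ref{Lem_CRT}.  Then $\mathcal{U} = \{ B \in \mathcal{B} : e_B \notin \mathfrak{n} \}$ is an ultrafilter.  For $a \in R$, let $V(a)$ be the set of $p \in \Pi$ that divide $a$.  By Lemma \ref{Lem_CRT}, $a$ divides $e_{\Pi \setminus V(a)}$, so $a \in \mathfrak{n}$ implies $V(a) \in \mathcal{U}$.  If $a \notin \mathfrak{n}$, choose $b$ with $ab - 1 \in \mathfrak{n}$.  Then $V(ab-1) \in \mathcal{U}$ is disjoint from $V(a)$, so $V(a) \notin \mathcal{U}$.  Thus, for atomic $\xi$,
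 \[
  R/\mathfrak{n} \models \xi(a) \iff \{ p \in \Pi : M/p \models \xi(a) \} \in \mathcal{U}.
 \]
 This extends to all $\xi$ as in the proof of \L o\'s's theorem, using least witnesses and Lemma \ref{Lem_CRT} for the existential quantifier.  Hence, $R/\mathfrak{n} \models \tau$.
\end{proof}

The weak pigeonhole principle entered only through Proposition \ref{Prop_ResPF}, so it is natural to ask whether it can be dropped.

\begin{ques}
 If $M \models \ID$ and $p \in M$ is a nonstandard prime, must $M/p$ be pseudofinite?
\end{ques}

A positive answer would show that $\ID$ proves the existence of a quadratic non-residue modulo every odd prime.  We do not know whether it does.

\end{document}
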